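\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ot}{\tilde O}
\newcommand{\Oh}{\hat O}
\newcommand{\R}{\mathcal R}
\newcommand{\poly}{\operatorname{poly}}

\title{Fully Dynamic $(2+\epsilon)$-Approximate Shortest Paths\\ in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We break the linear-time barrier for fully dynamic all-pairs shortest paths (APSP) with stretch $2+\epsilon$. For weighted undirected graphs with $m$ edges and $n$ nodes, the best known update time has been $m^{1+o(1)}$ [Bernstein, FOCS 2009], which is the cost of running Dijkstra's algorithm from scratch.

Our first result is $(2+\epsilon)$-APSP with update and query time $m^{4/5+o(1)}$. To our knowledge, no algorithm with stretch below $3$ was known to be polynomially faster than recomputation on sparse graphs. Our second result is $(2+\epsilon)$-APSP with \emph{constant} query time and update time $n^{1+o(1)}m^{1/3}$, for $m\ge n^{3/2}$. This is at most $n^{5/3+o(1)}$, where the previous bound for dense graphs was quadratic.

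Under standard hypotheses, the first result cannot have subpolynomial query time, and no combinatorial algorithm achieves the second with stretch $2-\epsilon$. Both algorithms are combinatorial and randomized. Their answers are always correct, and their amortized time bounds hold against an oblivious adversary.
\end{abstract}

\section{Introduction}
A dynamic graph algorithm answers queries about a graph that changes by one edge at a time. It is \emph{decremental} if edges can only be deleted, and \emph{fully dynamic} if they can also be inserted. Its efficiency is measured by its \emph{update time} and its \emph{query time}. For distance queries there is a simple baseline: store the graph and run Dijkstra's algorithm for every query, in $\Ot(m)$ time.\footnote{Throughout, $0<\epsilon<1$ is a constant and edge weights are polynomial in $n$. We write $\Ot(\cdot)$ to hide polylogarithmic factors and $\Oh(\cdot)$ to hide factors $n^{o(1)}$.} A basic question is for which approximation factors, or \emph{stretches}, this baseline can be beaten.

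\paragraph{Fully dynamic shortest paths.}
For large constant stretch, very fast algorithms are known: time $n^{\rho}$ per operation is possible for every constant $\rho>0$, with a stretch that is exponential in $1/\rho$ or worse~\cite{FGNS23,HLS24}. For stretch $1+\epsilon$, algebraic algorithms beat the baseline on dense graphs~\cite{BN19,BFN22}, but they spend time polynomially larger than $n$ per update.

In between lies the stretch $2+\epsilon$. In 2009, Bernstein~\cite{Ber09} achieved it with update time $m^{1+o(1)}$ and query time $O(\log\log\log n)$. This bound has since been matched deterministically~\cite{BGS21}, but it has not been improved; see the survey in~\cite{FGNS23}. Dory, Forster, Nazari, and de Vos~\cite{DFNV24} single out this lack of progress as a motivation for studying stretch $2+\epsilon$ in the decremental setting, where they obtain total update time about $m^{1/2}n^{3/2}$. In this paper we improve the fully dynamic bound itself.

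\subsection{Our Results}
We give two algorithms for weighted undirected graphs. Neither uses fast matrix multiplication. Randomness affects only their running times, which we bound against an oblivious adversary. Update times are amortized and in expectation.

\paragraph{$(2+\epsilon)$-APSP in sublinear time.}
Our first result beats recomputation at every density.

\begin{theorem}\label{thm:sub}
For all constants $0<\epsilon<1$ and $0<\theta\le 1/5$, there is a fully dynamic data structure for $(2+\epsilon)$-approximate APSP in weighted undirected graphs with update time $m^{1-\theta+o(1)}$ and, w.h.p., query time $\Ot(m^{2(1+\theta)/3})$. The preprocessing time is $m^{(4-2\theta)/3+o(1)}$. In particular, updates and queries can both be supported in time $m^{4/5+o(1)}$.
\end{theorem}

On graphs with $m=O(n)$ edges, we are not aware of an earlier algorithm with stretch below $3$ and time $m^{1-\Omega(1)}$ per operation, even for a single fixed pair of nodes. Under the OMv conjecture, the exponent $4/5$ cannot be lowered below $1/2$~\cite{HKNS15}.

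\paragraph{$(2+\epsilon)$-APSP with constant query time.}
Our second result improves Bernstein's update time for all $m\ge n^{3/2+\Omega(1)}$, without giving up anything in stretch or query time.

\begin{theorem}\label{thm:const}
For every constant $0<\epsilon<1$ and $m\ge n^{3/2}$, there is a fully dynamic data structure for $(2+\epsilon)$-approximate APSP in weighted undirected graphs with update time $n^{1+o(1)}m^{1/3}\le n^{5/3+o(1)}$ and constant worst-case query time. The preprocessing time is $n^{2+o(1)}m^{1/3}$.
\end{theorem}

For dense graphs and subpolynomial query time, the best previous update time for stretch $2+\epsilon$ was $\Ot(n^2)$, which already suffices for exact distances~\cite{DI04}.

\paragraph{Limitations.}
Weighted versions of known reductions, given in Section~\ref{sec:lb}, explain the form of both theorems. Under the OMv conjecture, subpolynomial query time forces update time $n^{1-o(1)}$. Hence the polynomial query time in Theorem~\ref{thm:sub} is necessary, and Theorem~\ref{thm:const} cannot extend to the sparsest graphs. Under the combinatorial $4$-clique hypothesis, combinatorial algorithms need time $m^{1-o(1)}$ per operation for stretch $5/3-\epsilon$. If queries are to take constant time, the same holds for stretch $2-\epsilon$, so the stretch in Theorem~\ref{thm:const} is optimal up to $\epsilon$. We leave open the best exponents, sublinear time for stretches between $5/3$ and $2$, and adaptive adversaries.

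\subsection{Related Work}
\paragraph{Static algorithms.}
Random landmarks and the balls they delimit are the basis of the oracles of Thorup and Zwick~\cite{TZ05}. For stretch $2$ they were used in~\cite{CZ01,BK10,PR14,DFK24}. We borrow two ideas from Baswana and Kavitha~\cite{BK10}. A detour to a node at distance at most half the path length costs only a factor $2$. Also, shortest paths inside balls use only a sparse set of light edges.

\paragraph{Decremental algorithms.}
Single-source distances can be maintained with stretch $1+\epsilon$ in almost-linear total time~\cite{HKN18,BGS21}. The deterministic algorithm of~\cite{BGS21} is our only black box. Decremental APSP with small stretch is studied in~\cite{RZ12,DFNV24,KRS26}. Our lazily updated radii, and our heaps of rounded estimates, follow~\cite{DFNV24}.

\paragraph{Fully dynamic algorithms.}
Roditty and Zwick~\cite{RZ12} obtain stretch $1+\epsilon$ with update time $\Ot(mn/t)$ and query time $O(t)$ for a range of $t$. They work in phases and start a decremental search at every insertion, as does Bernstein~\cite{Ber09}; we use both devices. Sketch graphs on the recently updated nodes lead to sublinear time for larger stretch~\cite{ACT14,FGH21,FGNS23}. Running Bernstein's algorithm on a dynamic $3$-spanner~\cite{BKS12} gives stretch $6+\epsilon$ with update time $\Oh(n^{3/2})$. Choosing cluster centers by random priorities is a standard tool for such spanners.

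Among the algebraic results are stretch $1+\epsilon$ with update time $O(n^{1.863})$ and query time $O(n^{0.666})$~\cite{BN19}. In unweighted graphs, one can maintain a single pair with stretch $1+\epsilon$ in time $O(n^{1.407})$~\cite{BFN22}, and exact distances in time $O(n^{1.58})$ per operation~\cite{BKP26}.

\section{High-Level Overview}
Both algorithms work in \emph{phases} of $K$ updates. The edges present at the start of a phase form a decremental graph $G_0$. The endpoints of the edges updated during the phase are called \emph{terminals}. Every path consists of inserted edges and of paths in $G_0$ whose ends are terminals or ends of the whole path.

\subsection{$(2+\epsilon)$-APSP in Sublinear Time}
The standard approach maintains decremental APSP on $G_0$ and answers a query by running Dijkstra's algorithm on the terminals. If the decremental structure has total time $\mathcal T$, this costs $\mathcal T/K+K^2$ per operation. On sparse graphs, even static stretch-$2$ oracles have size about $m^{5/3}$~\cite{PR14}, and $m^{5/3}/K+K^2\ge m^{10/9}$. We therefore do not maintain an oracle for $G_0$. We maintain only a stretch-$2$ sketch of the distances between the terminals, at a cost of $m\sqrt K$ per phase.

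\paragraph{A static sketch.}
Suppose that the degrees are bounded and that every path has a node at its midpoint. Sample $\sqrt K$ landmarks and compute their distances to all nodes. Around each terminal, grow a ball until it meets a landmark. A ball has about $m/\sqrt K$ nodes, so each of the two steps takes time about $m\sqrt K$.

Let $s,t$ be terminals at distance $\ell$. If one of them is within $\ell/2$ of a landmark, the route through this landmark has length at most $2\ell$. Otherwise both balls contain the midpoint $w$. Listing all pairs of balls that meet at $w$ is too slow. However, all terminals that see $w$ within distance $\ell/2$ are within $\ell$ of each other. We choose one of them as a \emph{leader} and connect the others to it by edges of weight $\ell$. This costs time linear in the sizes of the balls and again gives a route of length $2\ell$.

\paragraph{Dynamic challenges.}
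Deletions push landmarks away, so balls must grow. We recompute a ball only when its radius has grown by a constant factor, and in between we run decremental SSSP inside it. Replacing a leader is expensive, but a random leader is rarely replaced. The cost per operation becomes $m/\sqrt K+K^2$, which is $m^{4/5}$ for $K=m^{2/5}$.

\subsection{$(2+\epsilon)$-APSP with Constant Query Time}
Here we take $K=m^{1/3}$ and about $n/K$ landmarks. We maintain a sketch $H$ with $\Ot(nK)$ edges on all nodes, together with a table of distances in $H$ from landmarks and terminals to all nodes.

\paragraph{Paths through terminals.}
A query for $u,v$ cannot search. It has to leave $u$ or $v$ through a nearby \emph{pivot} whose row of the table is known. This detour can cost a factor $2$, and the distances in $H$ are already off by a factor $2$, so one expects stretch $4$. We show that the two errors offset each other. If $v$ has a close pivot, the detour at $v$ is cheap. If it does not, then $H$ is accurate near $v$. Averaging the bounds for the two ends gives stretch exactly $2$.

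\paragraph{Paths that avoid terminals.}
Rebuilding a decremental oracle in every phase is again too slow. We instead assign a path to the last time one of its nodes was updated, and keep $O(\log n)$ decremental \emph{archives} for earlier times. It matters here that deletions also create terminals. The edges at the nodes of the path have then not changed since its archive was built, so the archive can work with a fixed sparse set of light edges.

\paragraph{Outline.}
Section~\ref{sec:prelim} contains the tools shared by both algorithms. We prove Theorem~\ref{thm:sub} in Section~\ref{sec:sub} and Theorem~\ref{thm:const} in Section~\ref{sec:const}. The conditional lower bounds are in Section~\ref{sec:lb}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Terminology}
The graph $G=(V,E,w)$ is undirected and has $n$ nodes and integer weights in $[1,\poly(n)]$. At any time it has at most $m$ edges, where $n\le m\le n^2$. We write $d$ for distances in the current graph $G$. An update inserts or deletes an edge and \emph{touches} its two endpoints. A reinserted edge counts as a new edge. A query for $u\ne v$ must return a value $\hat d(u,v)$ with $d(u,v)\le\hat d(u,v)\le(2+\epsilon)d(u,v)$.

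The update sequence is fixed in advance. An algorithm has preprocessing time $P$ and update time $\tau$ if, starting from any graph, it processes $q$ updates in expected total time at most $P+q\tau$. We say w.h.p.\ for probability $1-n^{-c}$ with an arbitrarily large constant $c$. All our structures are discarded after $\poly(n)$ updates and always take polynomial time, so events of probability $n^{-c}$ do not affect the expectation.

A \emph{snapshot} of a dynamic graph is a copy that receives all later deletions and weight increases of its edges, but no insertions. Thus a snapshot of $G$ is always a subgraph of $G$ and of every later snapshot of $G$. Every edge keeps pointers to its copies, so forwarding a change is paid for by the structure that receives it.

We fix $\eta=\epsilon/100$ and $\gamma=1+\eta$. Note that $2\gamma^7\le 2+\epsilon$.

\subsection{Decremental Tools}
\paragraph{Single-source shortest paths.}
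\begin{theorem}[{\cite[Theorem 1.1]{BGS21}}]\label{thm:bgs}
Let $\epsilon'>0$ be a constant. Given an undirected graph with $m'$ edges and weight ratio $W$ undergoing edge deletions, a deterministic algorithm explicitly maintains $(1+\epsilon')$-approximate distances from a fixed source to all nodes in total time $m'^{\,1+o(1)}\operatorname{polylog}W$.
\end{theorem}

Let $\R$ consist of $0$, $\infty$, and the powers $\gamma^{j/2}$, $j\ge0$, up to a sufficiently large polynomial in $n$. Then $|\R|=\Ot(1)$. We run Theorem~\ref{thm:bgs} with $1+\epsilon'=\gamma^{1/2}$, replace every estimate by its maximum so far, and round up to $\R$. Since distances only increase, the resulting estimates are $\gamma$-approximate, lie in $\R$, and never decrease. In particular, each changes $\Ot(1)$ times.

We call this an \emph{SSSP instance}. It is deterministic, reports all changes, and takes total time $\Oh(m'+1)$. Nodes outside its graph have estimate $\infty$. It also supports weight increases within $\R$: represent an edge by one subdivided parallel copy for each possible weight, and delete the copies that are too light.

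\paragraph{Landmarks and balls.}
Let $G_0$ be a decremental graph of polynomial size with distances $d_0$. Let $A$ be a fixed set of \emph{landmarks}, and let $r(v)=d_0(v,A)$. We run an SSSP instance $\delta_a$ from each $a\in A$. Using a heap for each node $v$, we maintain a \emph{pivot} $p(v)\in A$ that minimizes $\delta_a(v)$.

Terminals may be declared at any time. To \emph{grow the ball} of a terminal $t$, we do the following.
\begin{enumerate}
\item Run Dijkstra's algorithm from $t$ in $G_0$, with a fixed tie-breaking rule, and stop just before it settles a landmark. Let $B(t)$ be the set of settled nodes, and store the current value $R(t):=r(t)$, which may be $\infty$.
\item Start an SSSP instance $\beta_t$ from $t$ in the \emph{local graph} of $t$. This graph consists of all edges of $G_0$ with an endpoint in $B(t)$. It replaces the previous local graph of $t$, if there is one.
\end{enumerate}
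We grow the ball when $t$ is declared, and again whenever $\min_{a\in A}\delta_a(t)>\gamma^2R(t)$. We call all of this the \emph{ball structure} of $(G_0,A)$. Optionally, a fixed set of \emph{extra edges} of $G_0$ is included in every local graph.

\begin{lemma}\label{lem:ball}
At all times, the following hold for all nodes $u,v$ and all terminals $t$.
\begin{enumerate}[(i)]
\item If $r(u)<\infty$, then $\delta_{p(u)}(u)+\delta_{p(u)}(v)\le\gamma^2\bigl(2r(u)+d_0(u,v)\bigr)$.
\item $r(t)\le\gamma^2R(t)$, and every node $z$ with $d_0(t,z)<R(t)$ is in $B(t)$.
\item The ball of $t$ is grown $\Ot(1)$ times in total.
\item Suppose that $A$ contains a sample in which each node is included independently with probability $\sigma$. Then w.h.p.\ the search of Step 1, started at any node at any time, settles $\Ot(1/\sigma)$ nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $p=p(u)$. Then $d_0(p,u)\le\delta_p(u)\le\gamma r(u)$, and so $\delta_p(v)\le\gamma(\gamma r(u)+d_0(u,v))$.

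For (ii), the growth rule keeps $r(t)\le\min_a\delta_a(t)\le\gamma^2R(t)$. A node at distance less than $R(t)$ was also at distance less than $R(t)$ when the ball was grown, so it was settled.

For (iii), when the rule fires we have $\gamma r(t)\ge\min_a\delta_a(t)>\gamma^2R(t)$, so $R(t)$ grows by more than a factor $\gamma$. The rule never fires if $R(t)\in\{0,\infty\}$.

For (iv), fix a start node and a time. The order in which Dijkstra's algorithm settles the nodes does not depend on the sample. W.h.p.\ one of the first $O(\sigma^{-1}\log n)$ nodes in this order is sampled, if there are that many. Take a union bound over the polynomially many start nodes and times.
\end{proof}

\section{$(2+\epsilon)$-Approximate APSP in Sublinear Time}\label{sec:sub}
The algorithm has parameters $1\le\alpha\le K\le m$, which we set in Section~\ref{sec:subfinal}. It is rebuilt from scratch after every phase of $K$ updates. The set $T$ of terminals consists of the nodes touched in the current phase, so $|T|\le2K$.

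\subsection{Dynamic Data Structure}
\paragraph{Bounded degrees and short edges.}
Let $G_0$ be a snapshot of $G$ taken at the start of the phase. Put $k=\lceil1/\eta\rceil$ and $\mu=2mk$. We transform $G_0$ into a graph $G'$ as follows. Replace each node by a path of unit-weight edges that has one copy of the node for each incident edge (and at least one copy). Identify the node with one of its copies. Replace each edge $e$ by a path of $k$ edges, each of weight $2m\cdot w(e)$, between the two corresponding copies. Deleting $e$ deletes these $k$ edges.

The graph $G'$ is decremental and has size $O(m)$ and maximum degree $3$. Let $d'$ denote its distances. For distinct $s,t\in V$ we have two properties.
\begin{enumerate}[(P1)]
\item $\mu\, d_0(s,t)\le d'(s,t)\le\gamma\mu\, d_0(s,t)$. Indeed, the unit-weight edges have total weight at most $2m\le\eta\mu$.
\item Every edge on a shortest $s$--$t$ path in $G'$ has weight at most $\eta\, d'(s,t)$. Indeed, the path uses at least one subdivided edge, and it traverses all $k$ pieces of each one that it uses.
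\end{enumerate}

\paragraph{Groups and leaders.}
Sample every node of $G'$ into $A$ with probability $\alpha/m$, and maintain the ball structure of $(G',A)$ for the terminals $T$. In this section $r(v)=d'(v,A)$. For each node $w$ of $G'$ and each finite $\rho\in\R$, we maintain the \emph{group}
\[
S(w,\rho)=\{t\in T:\beta_t(w)\le\rho\}.
\]
At the start of the phase we draw a uniformly random ordering of $V$. The \emph{leader} of a nonempty group is its first member in this ordering.

\paragraph{The sketch.}
We maintain a multigraph $H$ on $T\cup A$ with the following edges:
\begin{enumerate}[(a)]
\item every edge $e$ that was inserted in this phase and is still present, with weight $\mu\, w(e)$;
\item for all $a\in A$ and $t\in T$, an edge $\{a,t\}$ of weight $\delta_a(t)$;
\item for every group $S(w,\rho)$, an edge of weight $2\rho$ from its leader to each other member.
\end{enumerate}
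Parallel edges are kept in a heap, so the lightest one is available in constant time.

\paragraph{Queries.}
To answer a query for $u,v$, we temporarily extend $H$. For each $x\in\{u,v\}\setminus T$, we run Dijkstra's algorithm from $x$ in $G'$ until just before it settles a landmark. Let $B(x)$ be the set of settled nodes. We add the following edges:
\begin{enumerate}[(a),resume]
\item for each $a\in A$, an edge $\{a,x\}$ of weight $\delta_a(x)$;
\item for each $w\in B(x)$ and each nonempty group $S(w,\rho)$, an edge of weight $d'(x,w)+\rho$ from $x$ to the leader of the group;
\item if $u,v\notin T$, then for each $w\in B(u)\cap B(v)$ an edge $\{u,v\}$ of weight $d'(u,w)+d'(w,v)$.
\end{enumerate}
We compute $d_H(u,v)$ by Dijkstra's algorithm and return $\hat d(u,v)=d_H(u,v)/\mu$.

\subsection{Time Analysis}
\begin{lemma}\label{lem:subtime}
A phase takes expected total update time $\Oh(\alpha m+Km/\alpha+K^2)$. W.h.p.\ every query takes time $\Ot(m/\alpha+K^2)$.
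\end{lemma}
\begin{proof}
W.h.p.\ $|A|=\Ot(\alpha)$, so the landmark instances take time $\Oh(\alpha m)$. By Lemma~\ref{lem:ball}(iii) and (iv), we grow $\Ot(K)$ balls, each with $\Ot(m/\alpha)$ nodes. Since degrees are at most $3$, each local graph also has size $\Ot(m/\alpha)$. The balls and their instances thus take time $\Oh(Km/\alpha)$. Setting up $H$ and maintaining the edges of types (a) and (b) takes time $\Ot(K^2)$.

It remains to bound the cost of the edges of type (c). Consider one local graph of a terminal $t$, a node $w$ of this graph, and a value $\rho$. As $\beta_t(w)$ does not decrease while this local graph is in use, $t$ joins and leaves $S(w,\rho)$ at most once on its account. So there are $\Ot(Km/\alpha)$ membership changes in total. We process them one at a time, in an order that does not depend on the random ordering of $V$, and we store each group in a balanced search tree.

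Condition on $A$. The sequence of membership changes is then fixed. Suppose that $t$ joins or leaves a group, and let $S$ be the version of the group that contains $t$. With probability $1/|S|$, the node $t$ is the leader of $S$, and we replace $O(|S|)$ edges of $H$. Otherwise we add or remove one edge. The expected cost is $\Ot(1)$ per change.

In a query, the two searches and the new edges take time $\Ot(m/\alpha+\alpha)$. The graph $H$ has $\Ot(K)$ nodes, so the final search takes time $\Ot(K^2)$.
\end{proof}

\subsection{Stretch Analysis}
\begin{lemma}\label{lem:subseg}
During a query for $u,v$, all distinct $s,t\in T\cup\{u,v\}$ satisfy $d_H(s,t)\le2\gamma^6d'(s,t)$.
\end{lemma}
\begin{proof}
Let $\ell=d'(s,t)<\infty$. If $\min\{r(s),r(t)\}\le\gamma^4\ell/2$, then by Lemma~\ref{lem:ball}(i) the route through a pivot has length at most $\gamma^2(\gamma^4\ell+\ell)\le2\gamma^6\ell$.

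So assume that $r(s),r(t)>\gamma^4\ell/2$. Let $w$ be the first node on a shortest path from $s$ to $t$ in $G'$ with $d'(s,w)\ge\ell/2$. By (P2), both $d'(s,w)$ and $d'(w,t)$ are at most $(1/2+\eta)\ell\le\gamma^2\ell/2$.

Consider $x\in\{s,t\}$. If $x\notin T$, then $d'(x,w)<r(x)$, so the search of the query settles $w$. If $x\in T$, then $R(x)>\gamma^2\ell/2$ by Lemma~\ref{lem:ball}(ii). The subpath from $x$ to $w$ then lies in $B(x)$, and hence $\beta_x(w)\le\gamma^3\ell/2$.

If neither $s$ nor $t$ is a terminal, $H$ has an edge of type (f) of weight $\ell$. Otherwise let $\rho\le\gamma^3\ell/2$ be the largest value of $\beta_x(w)$ over the terminals $x\in\{s,t\}$. These terminals belong to $S(w,\rho)$. Each of $s$ and $t$ is either the leader of this group or is joined to the leader by an edge of type (c) or (e) of weight at most $\gamma^3\ell$. Thus $d_H(s,t)\le2\gamma^3\ell$.
\end{proof}

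\begin{lemma}\label{lem:substretch}
Every query returns a value with $d(u,v)\le\hat d(u,v)\le2\gamma^7d(u,v)$.
\end{lemma}
\begin{proof}
Let $G^*$ be $G'$ together with the edges of type (a). The weight of every edge of $H$ is at least the distance between its endpoints in $G^*$. For types (c) and (e), this holds because every member of $S(w,\rho)$ is within distance $\rho$ of $w$. Also $d_{G^*}(u,v)\ge\mu\, d(u,v)$, as one sees by contracting the unit-weight edges. This gives the lower bound.

For the upper bound, split a shortest $u$--$v$ path in $G$ into edges inserted in this phase and maximal subpaths in $G_0$. The inserted edges are in $H$, with their weights scaled by $\mu$. Each subpath has both ends in $T\cup\{u,v\}$. By (P1) and Lemma~\ref{lem:subseg}, its ends are joined in $H$ by a path of at most $2\gamma^7\mu$ times its length. Summing over the pieces proves the lemma.
\end{proof}

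\subsection{Putting Everything Together}\label{sec:subfinal}
\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Correctness is Lemma~\ref{lem:substretch}. Set $K=\lceil m^{(1+\theta)/3}\rceil$ and $\alpha=m^{(1-2\theta)/3}$. Then $\alpha m/K\le m^{1-\theta}$. Both $m/\alpha$ and $K^2$ are $O(m^{2(1+\theta)/3})$, which is $O(m^{1-\theta})$ because $\theta\le1/5$. By Lemma~\ref{lem:subtime}, the query time is as claimed, and a phase costs $\Oh(Km^{1-\theta})=\Oh(m^{(4-2\theta)/3})$. We charge the first phase to preprocessing and every other phase to the $K$ updates before it.
\end{proof}

\section{$(2+\epsilon)$-Approximate APSP with Constant Query Time}\label{sec:const}
Let $K=\lceil m^{1/3}\rceil$. Since $n^{3/2}\le m\le n^2$, we have $K\le n\le K^2$ and $m\le K^3$. We group phases of $K$ updates into \emph{epochs} of $2^{\lceil\log_2(n/K)\rceil}$ phases, so an epoch has $\Theta(n)$ updates. At the start of an epoch we discard everything and sample each node into a set $A_0$ with probability $1/K$.

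\subsection{Dynamic Data Structure}
\paragraph{Light edges.}
Let $G_s$ be a snapshot of $G$. At the moment it is taken, let $h_s(z)$ be the weight of the lightest edge from $z$ to a node of $A_0$, or $\infty$ if there is none. Let $L_s$ be the set of edges $\{z,z'\}$ with $w(z,z')<h_s(z)$ or $w(z,z')<h_s(z')$. Afterwards $L_s$ only loses the edges that are deleted. W.h.p., every node of large enough degree has a neighbor in $A_0$ along one of its $O(K\log n)$ lightest edges. Hence $|L_s|=\Ot(nK)$.

\paragraph{Archives.}
An \emph{archive} is built from a snapshot $G_s$ and a fixed set $T_s$ of terminals. All archives write to a common table of heaps $Q_{u,v}$, one for each ordered pair $u,v\in V$. An archive maintains the following.
\begin{enumerate}
\item The ball structure of $(G_s,A_0)$ for the terminals $T_s$, with extra edges $L_s$. We write $\beta^s_t$ for its local estimates, and $B_s(t)$ and $R_s(t)$ for its balls and radii.
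\item For each $t\in T_s$, an SSSP instance $\lambda^s_t$ from $t$ in the graph $(V,L_s)$.
\item A fixed sample $A_s\subseteq T_s$, which contains each terminal with probability $\sigma_s=\min\{1,n/(K|T_s|)\}$.
\item For each node $u$, a set of \emph{selected} terminals. A terminal $t\in T_s$ is selected for $u$ from the first moment at which $\lambda^s_t(u)<\min_{a\in A_s}\lambda^s_a(u)$. The minimum over an empty set is $\infty$.
\item For each $u$, each $t$ selected for $u$, and each $v$, an entry in $Q_{u,v}$ with key $\lambda^s_t(u)+\beta^s_t(v)$.
\end{enumerate}
When an archive is discarded, its entries are removed.

We schedule the archives by the logarithmic method~\cite{BS80}. At the start of an epoch we build an archive with $T_s=V$. Now suppose that phase $i$ of the epoch ends and is not the last one. Let $2^j$ be the largest power of two that divides $i$. We build an archive that \emph{covers} the phases $i-2^j+1,\dots,i$. Its terminals are the nodes touched in these phases, and we discard the archives that covered any of them before. Thus $O(\log n)$ archives are alive at any time. Apart from the first one, they cover the completed phases by disjoint intervals, and each was built at the end of its interval.

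\paragraph{The current phase.}
At the start of a phase, once the archives are in place, we take a snapshot $G_0$ with light edges $L_0$. Let $A$ be the union of $A_0$ and the sets $A_s$ of all live archives. W.h.p.\ $|A|=\Ot(n/K)=\Ot(K)$. Let $T$ be the set of nodes touched in the current phase. We maintain the ball structure of $(G_0,A)$ for the terminals $T$, without extra edges. The symbols $r,\delta_a,p,\beta_t,B,R$ refer to this structure from now on.

We also maintain a multigraph $H$ on $V$ with the following edges, omitting loops and edges of infinite weight:
\begin{enumerate}[(a)]
\item the edges of $L_0$;
\item all edges of $G$ that have an endpoint in $T$;
\item for all $a\in A$ and $v\in V$, an edge $\{a,v\}$ of weight $\delta_a(v)$;
\item for all $t\in T$ and $v\in V$, an edge $\{t,v\}$ of weight $\beta_t(v)$.
\end{enumerate}
When the ball of $t$ is grown again, its edges of type (d) are deleted and new ones are inserted. Apart from insertions, $H$ undergoes only deletions and weight increases within $\R$.

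\paragraph{The distance table.}
An \emph{event} occurs at every landmark at the start of the phase. An event also occurs at a node whenever it is touched or its ball is grown. Every edge that enters $H$ after the start of the phase does so together with an event at one of its endpoints.

For each event $c$, once $H$ has been brought up to date, we start an SSSP instance $\kappa_c$ from the node of the event in a snapshot of $H$. Using one heap per entry, we maintain
\[
D(x,v)=\min_c\bigl(\kappa_c(x)+\kappa_c(v)\bigr)\qquad\text{for all }x\in A\cup T\text{ and }v\in V.
\]
After each update we recompute, for every node $v$, a terminal $q(v)\in T$ that minimizes $D(\cdot,v)$.

\paragraph{Queries.}
The answer $\hat d(u,v)$ is the smallest of the following values:
\begin{itemize}
\item the minimum keys of $Q_{u,v}$ and $Q_{v,u}$;
\item $D(\pi,u)+D(\pi,v)$ for $\pi\in\{p(u),q(u),p(v),q(v)\}$.
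\end{itemize}
Values that do not exist are skipped. A query takes constant time.

\subsection{Time Analysis}
\begin{lemma}\label{lem:archtime}
W.h.p., an archive takes total time $\Oh(nK(K+|T_s|))$ over its lifetime.
\end{lemma}
\begin{proof}
Taking the snapshot and running the instances from $A_0$ takes time $\Oh(mn/K)=\Oh(nK^2)$. By Lemma~\ref{lem:ball}(iv), a ball has $\Ot(K)$ nodes. So it is grown in time $\Ot(nK)$, and its local graph has $\Ot(nK)$ edges. By Lemma~\ref{lem:ball}(iii), all instances $\beta^s_t$ and $\lambda^s_t$ together take time $\Oh(nK|T_s|)$. Selections are detected in total time $\Ot(n|T_s|)$, by keeping for each $u$ the sampled terminals and the unselected terminals in two heaps keyed by $\lambda^s_t(u)$.

Next we show that only $\Ot(1/\sigma_s)$ terminals are ever selected for a node $u$. For a finite $\rho\in\R$, let $X_\rho=\{t\in T_s:\lambda^s_t(u)\le\rho\}$. This set only shrinks. Its evolution is determined by $A_0$ and the updates, so it is independent of $A_s$. Therefore, w.h.p., it has size $\Ot(1/\sigma_s)$ whenever it is disjoint from $A_s$. If $t$ becomes selected while $\lambda^s_t(u)=\rho$, then $X_\rho$ is disjoint from $A_s$ at that moment. So $t$ belonged to $X_\rho$ at the first moment at which $X_\rho$ was disjoint from $A_s$. Summing over $\rho$ proves the claim.

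The archive thus creates $\Ot(n^2/\sigma_s)=\Ot(n^2+nK|T_s|)$ heap entries. Each key changes $\Ot(1)$ times, since a terminal has $\Ot(1)$ local instances. Finally, $n^2\le nK^2$.
\end{proof}

\begin{lemma}\label{lem:phasetime}
W.h.p., the structures of the current phase take total time $\Oh(nK^2)$.
\end{lemma}
\begin{proof}
As in the previous proof, the ball structure takes time $\Oh(|A|m+|T|nK)=\Oh(nK^2)$. There are $\Ot(K)$ events, and $\Ot(nK)$ edges ever enter $H$. The instances $\kappa_c$ therefore take time $\Oh(nK^2)$. The heaps for $D$ contain one entry for each triple $(x,v,c)$. These are $\Ot(nK^2)$ entries, each of which changes $\Ot(1)$ times. Recomputing $q(\cdot)$ takes time $O(nK)$ per update.
\end{proof}

\subsection{Stretch Analysis}
We first show that the table is accurate for $H$.

\begin{lemma}\label{lem:table}
For all $x\in A\cup T$ and $v\in V$, we have $d_H(x,v)\le D(x,v)\le\gamma\, d_H(x,v)$.
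\end{lemma}
\begin{proof}
The lower bound holds because every snapshot of $H$ is a subgraph of $H$. For the upper bound, take a shortest path from $x$ to $v$ in $H$. There has been an event at $x$, so we can let $c$ be a most recent event at a node of this path. No edge of the path entered $H$ after $\kappa_c$ was started, since it would have come with a later event at one of its endpoints. So the whole path is in the snapshot of $c$, and it passes through the source of $\kappa_c$. This gives $\kappa_c(x)+\kappa_c(v)\le\gamma\, d_H(x,v)$.
\end{proof}

Next we show that short paths consist of light edges.

\begin{lemma}\label{lem:light}
Let $P$ be a path in $G_0$ that starts at a node $v$ and has length less than $r(v)$. Then $P$ is contained in $H$. Moreover, if $G_s$ is the snapshot of a live archive and no node of $P$ has been touched since it was taken, then $P$ is contained in $L_s$.
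\end{lemma}
\begin{proof}
Let $\{z,z'\}$ be an edge of $P$, where $z$ comes first. Then $w(z,z')+d_0(v,z)<r(v)\le d_0(v,z)+r(z)$, and so $w(z,z')<r(z)$.

Suppose that $z$ has not been touched since $G_s$ was taken, where we also allow $G_s=G_0$. Then $z$ has the same edges as it had at that time, and all of them are in $G_0$. Since $A_0\subseteq A$, we get $r(z)\le h_s(z)$. Hence $\{z,z'\}\in L_s$.

This proves the second claim. It also proves the first, because either $z\notin T$ and the edge is in $L_0$, or $z\in T$ and the edge is of type (b).
\end{proof}

The next lemma says that $H$ has stretch $2$ from every terminal, and that it is more accurate towards nodes that are far from all landmarks.

\begin{lemma}\label{lem:seg}
Let $t\in T$ and $v\in V$ with $\ell=d_0(t,v)<\infty$, and let $\rho=\min\{r(v),\ell\}$. Then
\[
d_H(t,v)\le\gamma^4\min\{2\ell,\;3\ell-2\rho\}.
\]
\end{lemma}
\begin{proof}
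Suppose first that $\ell<R(t)+r(v)$. On a shortest path from $t$ to $v$ in $G_0$, let $y$ be the first node with $d_0(t,y)\ge R(t)$, or let $y=v$ if there is none. All nodes before $y$ are in $B(t)$ by Lemma~\ref{lem:ball}(ii). So the subpath up to $y$ is in the local graph of $t$, and $d_H(t,y)\le\gamma\, d_0(t,y)$ by an edge of type (d). If $y\ne v$, the rest of the path has length at most $\ell-R(t)<r(v)$, so it is in $H$ by Lemma~\ref{lem:light}. Thus $d_H(t,v)\le\gamma\ell$, which suffices because $\rho\le\ell$.

Otherwise $\rho=r(v)$ and $r(t)\le\gamma^2R(t)\le\gamma^2(\ell-\rho)$. Lemma~\ref{lem:ball}(i) and the edges of type (c) give
\[
d_H(t,v)\le\gamma^2\bigl(\ell+2\min\{r(t),r(v)\}\bigr)\le\gamma^4\bigl(\ell+2\min\{\ell-\rho,\rho\}\bigr).
\]
The last minimum is at most $\ell/2$ and at most $\ell-\rho$.
\end{proof}

\begin{lemma}\label{lem:conststretch}
Every query returns a value with $d(u,v)\le\hat d(u,v)\le2\gamma^5d(u,v)$.
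\end{lemma}
\begin{proof}
All estimates, and all edge weights of $H$, are at least the corresponding distances in the current graph $G$. This gives the lower bound. For the upper bound, let $P$ be a shortest $u$--$v$ path in $G$, and let $\ell>0$ be its length. An edge of $G$ with an endpoint outside $T$ belongs to $G_0$. We distinguish three cases.

\medskip\noindent
\emph{Case 1: $P$ contains a node of $T$.}
Let $t_1$ and $t_2$ be the first and the last such node. Put $x=d(u,t_1)$, $z=d(t_1,t_2)$ and $y=d(t_2,v)$, so that $\ell=x+z+y$. The first and the last of these three subpaths lie in $G_0$, so $x=d_0(u,t_1)$ and $y=d_0(t_2,v)$. Let
\[
\rho_u=\min\{r(u),x\}\qquad\text{and}\qquad\rho_v=\min\{r(v),y\}.
\]
Cut the middle subpath at all nodes of $T$. Each piece is an edge of type (b), or a path in $G_0$ that starts at a terminal. Lemma~\ref{lem:seg} therefore gives
\begin{equation}\label{eq:rest}
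d_H(t_1,t_2)\le2\gamma^4z\qquad\text{and}\qquad d_H(t_2,v)\le\gamma^4(3y-2\rho_v).
\end{equation}
We claim that some $\pi\in\{p(u),q(u)\}$ satisfies
\begin{equation}\label{eq:pivot}
d_H(\pi,u)+d_H(\pi,t_1)\le\gamma^2(x+2\rho_u).
\end{equation}
If $r(u)\le x$, this is Lemma~\ref{lem:ball}(i) for $\pi=p(u)$. If $x<r(u)$, then $\rho_u=x$, and $d_H(u,t_1)\le x$ by Lemma~\ref{lem:light}. For $\pi=q(u)$, Lemma~\ref{lem:table} gives
\[
d_H(\pi,u)\le D(\pi,u)\le D(t_1,u)\le\gamma x.
\]
By the triangle inequality, the left side of~\eqref{eq:pivot} is then at most $2\gamma x+x\le 3\gamma^2x$. This proves the claim.

Combining \eqref{eq:rest}, \eqref{eq:pivot} and Lemma~\ref{lem:table}, we obtain
\[
\hat d(u,v)\le D(\pi,u)+D(\pi,v)\le\gamma^5\,(x+2z+3y+2\rho_u-2\rho_v).
\]
Exchanging the roles of $u$ and $v$ gives
\[
\hat d(u,v)\le\gamma^5\,(3x+2z+y+2\rho_v-2\rho_u).
\]
The average of these two bounds is $2\gamma^5(x+z+y)=2\gamma^5\ell$.

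\medskip\noindent
\emph{Case 2: $P$ avoids $T$, and $\min\{r(u),r(v)\}\le\gamma^2\ell/2$.}
Now $P$ lies in $G_0$. By Lemma~\ref{lem:ball}(i) and Lemma~\ref{lem:table}, one of the pivots $p(u)$ and $p(v)$ gives the value at most $\gamma^3(\gamma^2\ell+\ell)\le2\gamma^5\ell$.

\medskip\noindent
\emph{Case 3: $P$ avoids $T$, and $r(u),r(v)>\gamma^2\ell/2$.}
Again $P$ lies in $G_0$. Consider the most recently built live archive that has a terminal $t$ on $P$. It exists because the first archive has $T_s=V$. Every later update belongs to the current phase or is covered by a more recent live archive. So no node of $P$ has been touched since the snapshot $G_s$ was taken. In particular, $P$ lies in $G_s$. By symmetry, assume that $d(u,t)\le\ell/2$.

Let $x$ be the last node of $P$ with $d(u,x)\le\ell/2$, and let $y$ be the next node. The subpaths from $u$ to $x$ and from $v$ to $y$ have length at most $\ell/2$, so both lie in $L_s$ by Lemma~\ref{lem:light}. The terminal $t$ is on the first of them, and hence $\lambda^s_t(u)\le\gamma\, d(u,t)$.

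We show that the remaining edge $\{x,y\}$ is in the local graph of $t$ in the archive. Since $G_s\subseteq G_0$ and $A_0\subseteq A$, Lemma~\ref{lem:ball}(ii) gives
\[
\gamma^2R_s(t)\ge d_{G_s}(t,A_0)\ge r(t)\ge r(u)-d(u,t)>\gamma^2\bigl(\ell/2-d(u,t)\bigr)\ge\gamma^2d_{G_s}(t,x).
\]
So $x\in B_s(t)$. The local graph includes $L_s$, and therefore contains the whole subpath from $t$ to $v$. It follows that $\beta^s_t(v)\le\gamma\, d(t,v)$.

Finally, every $a\in A_s$ is a landmark of the current phase, and $L_s\subseteq G_0$. Hence
\[
\lambda^s_a(u)\ge d_0(a,u)\ge r(u)>\gamma\ell/2\ge\lambda^s_t(u).
\]
So $t$ is selected for $u$, and $Q_{u,v}$ contains the key $\lambda^s_t(u)+\beta^s_t(v)\le\gamma\ell$.
\end{proof}

\subsection{Putting Everything Together}
\begin{proof}[Proof of Theorem~\ref{thm:const}]
Correctness is Lemma~\ref{lem:conststretch}, and queries take constant time. By Lemma~\ref{lem:phasetime}, the current phase costs $\Oh(nK)$ per update.

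An archive that covers $2^j$ phases has at most $2^{j+1}K$ terminals. By Lemma~\ref{lem:archtime} it costs $\Oh(2^jK\cdot nK)$, which we charge to the $2^jK$ updates it covers. An update is charged at most once for each $j$. The first archive of an epoch costs $\Oh(n^2K)$, which we charge to the $\Theta(n)$ updates of the previous epoch, or to preprocessing.

The update time is thus $\Oh(nK)=n^{1+o(1)}m^{1/3}$, and the preprocessing time is $\Oh(n^2K)$.
\end{proof}

\section{Conditional Lower Bounds}\label{sec:lb}
The reductions in this section are weighted versions of those in~\cite{HKNS15,GWW20,JX22}. We include them to delimit our results, and we do not claim the technique as new. We use two hypotheses, both for randomized algorithms.

The first is the OMv conjecture. As shown in~\cite{HKNS15}, it implies the following for every constant $b>0$. After polynomial preprocessing of a Boolean $n\times n^b$ matrix, one cannot multiply it with vectors arriving online in amortized time $n^{1+b-\Omega(1)}$ per vector. The second is the combinatorial $4$-clique hypothesis. It states that no combinatorial algorithm detects a $4$-clique in an $N$-node graph in time $N^{4-\Omega(1)}$.

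\begin{proposition}
Let $\epsilon,\theta>0$ be constants, and consider fully dynamic APSP in weighted undirected graphs.
\begin{enumerate}[(i)]
\item Under the OMv conjecture, no algorithm has stretch $3-\epsilon$, polynomial preprocessing time, update time $O(n^{1-\theta})$ and query time $n^{o(1)}$. This holds even if $m=O(n^{1+b})$, for any constant $0<b\le1$.
\item Under the combinatorial $4$-clique hypothesis, no combinatorial algorithm has stretch $5/3-\epsilon$, preprocessing time $O(m^{2-\theta})$, and update and query time $O(m^{1-\theta})$.
\item Under the same hypothesis, no combinatorial algorithm has stretch $2-\epsilon$, preprocessing time $O(m^{2-\theta})$, update time $O(m^{1-\theta})$ and query time $O(m^{1/2-\theta})$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use \emph{heavy} edges of weight $M$ and edges of weight $1$, where $M$ is a sufficiently large constant depending on $\epsilon$.

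For (i), create a node for each row and each column of the matrix, and a heavy edge for each nonzero entry. Given a vector, join a source $s$ by edges of weight $1$ to exactly the columns in its support. A row is at distance $M+1$ from $s$ if its entry of the product is $1$, and at distance at least $3M$ otherwise. A vector needs $O(n^b)$ updates and $n$ queries, which would take time $n^{1+b-\Omega(1)}$.

For (ii), let $X$ be an $N$-node graph. Create copies $x_1,\dots,x_6$ of each of its nodes $x$. For every ordered pair $x,y$ of adjacent nodes, add the heavy edges $\{x_1,y_2\}$, $\{x_3,y_4\}$ and $\{x_5,y_6\}$. Then $m=O(N^2)$. For each node $a$ of $X$ in turn, use $O(N)$ updates to make the weight-$1$ edges $\{x_2,x_3\}$ and $\{x_4,x_5\}$ present exactly for the neighbors $x$ of $a$. Query $x_1,x_6$ for every neighbor $x$ of $a$. The distance is $3M+2$ if $a$ and $x$ lie in a common $4$-clique. Otherwise it is at least $5M$, since every $x_1$--$x_6$ path has an odd number of heavy edges, and one with three yields such a clique. The $O(N^2)$ operations would take time $O(N^{4-2\theta})$.

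For (iii), keep only the first four copies of each node. For each $a$, query $x_1,y_4$ for all adjacent pairs $x,y$ of neighbors of $a$. The distance is $2M+1$ if $a,x,y$ lie in a common $4$-clique, and at least $4M$ otherwise. The $O(N^2)$ updates and $O(N^3)$ queries would take time $O(N^{4-2\theta})$.
\end{proof}

\end{document}
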